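\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\dd}{\mathsf d}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\osc}{osc}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Universality at every point of the spectrum for random matrices with external source and for biorthogonal ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Hermitian random matrices with an external source whose eigenvalue density is bounded above and below on an interval, and biorthogonal ensembles with a general analytic interaction. The external field is any confining real analytic function. We prove that near each point of the limiting spectrum, both models agree asymptotically in total variation with a unitary invariant ensemble in an effective analytic field. Consequently a local limit exists at every such point, critical points of all orders included, and it depends only on the order of vanishing of the density. In particular, the Painlev\'e universality classes and their double scaling limits extend to these models. The key step is an exact structure theorem: as a function of any two eigenvalues, the Harish-Chandra--Itzykson--Zuber integral is a biorthogonal interaction given by a Pick function in a strip whose width does not depend on the dimension.
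\end{abstract}

\section{Introduction}

\paragraph{The model}
The Hermitian matrix model with external source \cite{BH,ZJ} is the probability measure
\begin{equation}\label{source}
\frac1{Z_n}\exp\big(-n\Tr[V(M)-AM]\big)\,dM,\qquad A=\diag(a_1,\dots,a_n),
\end{equation}
on $n\times n$ Hermitian matrices. We take $a_j=\fa(\frac{j-1}n)$, where $\fa:[0,1]\to\R$ satisfies, for some $\kappa\ge1$,
\begin{equation}\label{bilip}
\kappa^{-1}(t-s)\le \fa(t)-\fa(s)\le\kappa(t-s),\qquad 0\le s<t\le1 .
\end{equation}
In other words, the $a_j$ are the quantiles of a density which is bounded above and below on an interval. This density need not be continuous, and $A$ need not be small.

\paragraph{Biorthogonal ensembles}
We also consider the biorthogonal ensembles \cite{Bor}
\begin{equation}\label{bio}
\frac1{Z_n}\prod_{i<j}(y_j-y_i)\big(f(y_j)-f(y_i)\big)\prod_{i=1}^n e^{-nV(y_i)}\,dy_i
\end{equation}
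on $\R^n$, for any real analytic $f$ with $f'>0$. The equi-spaced source $\fa(t)=t$ and the interaction $f(x)=e^x$ give the same eigenvalue distribution. This common member of the two families is the model of Claeys and Wang \cite{CW1,CW2}.

Put $\omega(x)=1+|x|$ for \eqref{source} and $\omega(x)=\log(2+|x|)+\log(2+|f(x)|)$ for \eqref{bio}. Our only assumption on the external field is that
\begin{equation}\label{growth}
V \text{ is real analytic on } \R,\qquad V(x)/\omega(x)\to+\infty\quad\text{as } x\to\pm\infty .
\end{equation}

\paragraph{The models as perturbations of a unitary ensemble}
Write $\Delta(y)=\prod_{i<j}(y_j-y_i)$. In both models the particles have a density proportional to
\begin{equation}\label{common}
\Delta(y)^2\,e^{H_n(y)}\prod_{i=1}^n e^{-nV(y_i)} .
\end{equation}
For \eqref{bio}, $H_n(y)=\sum_{i<j}\log\frac{f(y_i)-f(y_j)}{y_i-y_j}$. For \eqref{source}, $H_n$ is the logarithm of the Harish-Chandra--Itzykson--Zuber (HCIZ) integral \cite{HC,IZ}
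\begin{equation}\label{hciz}
e^{H(y)}=\int_{\mathrm U(n)}e^{\Tr(\diag(\alpha)\,\Theta\diag(y)\,\Theta^*)}\,d\Theta
=c_n\frac{\det(e^{\alpha_ky_l})_{k,l=1}^n}{\Delta(\alpha)\Delta(y)},
\end{equation}
with $\alpha_k=na_k$. For a general source, $H_n$ is not a sum of pair interactions. When $H_n=0$, we call \eqref{common} the unitary ensemble with field $V$.

\paragraph{Goal of the paper}
For unitary ensembles with an analytic field, the limiting density can vanish only with an exponent in the set
\begin{equation}\label{exponents}
\{0,2,4,\dots\}\cup\{\tfrac12,\tfrac52,\tfrac92,\dots\},
\end{equation}
the first series occurring at interior points and the second at edges \cite{DKM,DKMVZ}. The exponents $0$ and $\frac12$ lead to the sine and Airy kernels. At the other, critical, points one finds kernels related to Painlev\'e equations \cite{BI,CK,CV,CIK}.

The corresponding questions for \eqref{source} and \eqref{bio} are harder, since in general there is no Christoffel--Darboux formula and no Riemann--Hilbert problem of fixed size. Zinn-Justin \cite{ZJ} derived the sine kernel for \eqref{source} at a physical level of rigor. Sources with two distinct eigenvalues were studied in \cite{BK,BDK,MFS}. Figalli and Guionnet \cite{FG} proved bulk and edge universality for convex fields and weak coupling. Claeys and Wang \cite{CW2} obtained the sine and Airy kernels for the equi-spaced source and strongly convex $V$. They presented this as a first case of universality for general biorthogonal ensembles, and expected that more complicated limiting kernels could be reached as well. Related sine and Airy limits are known for smooth translation invariant pair interactions in sufficiently convex fields \cite{GV,KV}, and these two limits have been characterized by loop equations \cite{BoH}. For $f(x)=x^\theta$, see \cite{W,WX} on the hard edge and its transition to a soft edge. Critical kernels are also known to survive the addition of a small GUE matrix to a unitary ensemble \cite{CKLW}.

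Our goal is to treat all points of the spectrum at once, with the critical points as the main object. We show that \eqref{source} and \eqref{bio} are locally indistinguishable from a unitary ensemble, so that the entire list of unitary universality classes carries over, and no other class appears in the support.

\subsubsection*{Statement of results}

The equilibrium measure of a field $U$ is the probability measure minimizing $\mathcal E(\mu)+\int U\,d\mu$, where $\mathcal E(\mu)=-\iint\log|x-y|\,d\mu(x)d\mu(y)$. To each compactly supported probability measure $\mu$ we attach a real analytic function $v_\mu$. For \eqref{bio},
\[
v_\mu(x)=\int\log\frac{f(x)-f(y)}{x-y}\,d\mu(y).
\]
For \eqref{source}, $v_\mu$ is the first variation at $\mu$ of $\lim n^{-2}H_n$. It is constructed in Proposition~\ref{prop:rate}.

\begin{theorem}\label{thm:compare}
Consider either \eqref{source} with \eqref{bilip}, or \eqref{bio}, and assume \eqref{growth}.
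\begin{enumerate}
\item[(a)] There is a unique compactly supported probability measure $\mu$ which is the equilibrium measure of the real analytic field $U=V-v_\mu$. There is $C$ such that for large $n$, with probability at least $1-n^{-2}$,
\begin{equation}\label{rigid}
\sup_{x\in\R}\big|\#\{i:y_i\le x\}-n\mu((-\infty,x])\big|\le(\log n)^C .
\end{equation}
\item[(b)] Let $x_0\in\supp\mu$ and $\delta>0$. Compare the law of the particles in $[x_0-n^{-\delta},x_0+n^{-\delta}]$ with the corresponding law for the unitary ensemble with field $U$. For some $c>0$ and all large $n$, their total variation distance is at most $n^{-c}$.
\item[(c)] Let $V_n$ be real analytic fields with $\inf_nV_n/\omega\to+\infty$ at infinity. Suppose that each compact interval has a complex neighborhood in which $V_n-V$ is analytic and $O(n^{-c'})$, with $c'>0$. Let $\mu_n,U_n$ be associated with $V_n$ as in (a). Then (b) holds, for every $x_0\in\supp\mu$, for the model with field $V_n$ and the unitary ensemble with field $U_n$.
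\end{enumerate}
\end{theorem}

By (a) and \cite{DKM,DKMVZ}, $\mu$ is supported on finitely many intervals. At each $x_0\in\supp\mu$ its density satisfies
\[
\psi(x)\sim c_*|x-x_0|^\gamma\qquad\text{as } x\to x_0 \text{ in } \supp\mu,
\]
with $c_*>0$ and $\gamma$ in the set \eqref{exponents}.

\begin{theorem}\label{thm:univ}
For each $\gamma$ in \eqref{exponents} there is a point process $\mathcal X_\gamma$ on $\R$ with the following property. In every model of Theorem~\ref{thm:compare}(a), and at every $x_0\in\supp\mu$ with exponent $\gamma$, the points
\[
\pm(c_*n)^{\frac1{1+\gamma}}(y_i-x_0),\qquad i=1,\dots,n,
\]
converge to $\mathcal X_\gamma$ in total variation on every bounded interval, at a rate $O(n^{-c})$. The minus sign is taken at right edges.
\end{theorem}

Since $f(x)=x$ is allowed, a single unitary example identifies each $\mathcal X_\gamma$. Up to dilation and reflection, $\mathcal X_0$ and $\mathcal X_{1/2}$ are the sine and Airy processes, $\mathcal X_2$ has the Painlev\'e~II kernel of \cite{BI,CK}, and $\mathcal X_{5/2}$ has the $\mathrm P_{\mathrm I}^2$ kernel of \cite{CV}, with the deformation parameters equal to zero.

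The correspondence $V\mapsto U$ has the explicit inverse $V=U+v_\mu$, where $\mu$ is the equilibrium measure of $U$. Hence every class $\mathcal X_\gamma$ occurs for every source satisfying \eqref{bilip}. By part (c), so do the double scaling limits of unitary ensembles with polynomial fields at these points.

Some restriction on the source is necessary. If its spectrum has a gap, the exponent $\frac13$ and the Pearcey process can occur \cite{BH,BK}, and both theorems fail. We do not treat sources with vanishing or unbounded density, zeros of $f'$, or points outside $\supp\mu$. Our statements concern the laws of the point processes rather than pointwise asymptotics of kernels.

The case of a general source rests on the following result, valid for each finite $n$. Recall that a Pick function is an analytic self-map of the upper half-plane.

\begin{theorem}\label{thm:hciz}
Let $H$ be given by \eqref{hciz}, with $0<\alpha_{k+1}-\alpha_k\le\kappa$ for all $k$. For distinct real $y_3,\dots,y_n$,
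\begin{equation}\label{pair}
e^{H(z_1,z_2,y_3,\dots,y_n)}=e^{h(z_1)+h(z_2)}\,\frac{\Phi(e^{\kappa z_1})-\Phi(e^{\kappa z_2})}{z_1-z_2},\qquad |\Im z_1|,\,|\Im z_2|<\pi/\kappa,
\end{equation}
where $h$ is analytic in this strip, and $\Phi$ is a Pick function which is analytic and real on $(0,\infty)$. Both depend on $y_3,\dots,y_n$. For all $y\in\R^n$ and $i\ne j$,
\begin{equation}\label{twosided}
0\le\partial_i\partial_jH(y)-B_0(y_i-y_j)\le\frac{\kappa^2}4,\qquad
B_0(x):=\frac{\kappa^2}{4\sinh^2(\kappa x/2)}-\frac1{x^2}.
\end{equation}
\end{theorem}

The lower bound in \eqref{twosided} is an equality when all the gaps equal $\kappa$. In this sense the equi-spaced source is extremal.

\subsubsection*{Outline and heuristics of the proofs}

In Section~\ref{sec:hciz} we prove Theorem~\ref{thm:hciz} by counting zeros of exponential sums. It shows that $H_n$ acts as a smooth mean field interaction. We then compare dimensions $n$ and $2n$ by a maximum principle of Helffer--Sj\"ostrand type \cite{HS}, and obtain the force on one eigenvalue up to an error $O(\log^4n)$.

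In Section~\ref{sec:eq} we construct $\mu$ and prove \eqref{rigid}. A typical configuration is an approximate Fekete set, so a discrepancy argument in the spirit of Blatt \cite{Bl} applies. The idea of absorbing a smooth interaction in a self-consistent field appears in \cite{GV}.

In Section~\ref{sec:local} we condition on the particles outside a small window, as in \cite{ERSY,BEY,KM}. What remains is nearly an orthogonal polynomial ensemble, whose weight depends on the outside through a superposition of Cauchy kernels. Each Cauchy kernel changes the correlation kernel by an operator of bounded rank built from two consecutive orthonormal functions. A loop equation shows that these functions have little mass near $x_0$, whatever the exponent. The outside is therefore forgotten, and no limiting kernel needs to be computed.

The letters $C$ and $c$ denote positive constants, independent of $n$, which may change from line to line.

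\section{The HCIZ integral}\label{sec:hciz}

\subsection{Proof of Theorem \ref{thm:hciz}}

We use Descartes' rule: a nontrivial real combination of $k$ real exponentials has at most $k-1$ real zeros, counted with multiplicity.

\begin{lemma}\label{lem:zeros}
Under the assumptions of Theorem~\ref{thm:hciz}, $\det(e^{\alpha_ky_l})\ne0$ if $y_1=x+i\eta$ and $y_2=x-i\eta$, with $x\in\R$ and $0<\eta<\pi/\kappa$.
\end{lemma}

\begin{proof}
Otherwise a nontrivial real combination $F(s)$ of $\cos\eta s$, $\sin\eta s$ and $e^{(y_l-x)s}$, $l\ge3$, vanishes at $\alpha_1,\dots,\alpha_n$. Let $s_0<\dots<s_m$ be all its zeros in $[\alpha_1,\alpha_n]$. Then $m\ge n-1$ and $s_k-s_{k-1}<\pi/\eta$. The function $G=F''+\eta^2F$ is a combination of $n-2$ real exponentials. By Wirtinger's inequality,
\[
\int_{s_{k-1}}^{s_k}FG=\int_{s_{k-1}}^{s_k}(\eta^2F^2-F'^2)<0 .
\]
So $F(t_k)G(t_k)<0$ at some $t_k\in(s_{k-1},s_k)$, and $G\not\equiv0$.

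Let $1\le k\le m-1$. If $F$ changes sign at $s_k$, then $G(t_k)G(t_{k+1})<0$. If not, the zero $s_k$ has even order, and $G$ has the sign of $F$ in a punctured neighborhood of $s_k$. In both cases $G$ vanishes in $(t_k,t_{k+1})$. Thus $G$ has at least $n-2$ real zeros, which contradicts Descartes' rule.
\end{proof}

The real sums $\sum_kc_ke^{\alpha_kz}$ which vanish at $y_3,\dots,y_n$ form a two-dimensional space. Take a nonzero $g_1$ in it with $c_n=0$, and a nonzero $g_2$ with $c_1=0$. By Descartes' rule they form a basis, and the only real zeros of each are simple zeros at $y_3,\dots,y_n$. By antisymmetry, the determinant in \eqref{hciz} is a nonzero multiple of $g_1(z_1)g_2(z_2)-g_1(z_2)g_2(z_1)$.

Lemma~\ref{lem:zeros} now says that $\Im(g_2(z)\overline{g_1(z)})\neq0$ for $0<\Im z<\pi/\kappa$. Hence $g_1(z)/\prod_{l\ge3}(z-y_l)$ has no zeros in the strip $|\Im z|<\pi/\kappa$. After a change of sign, $g_2/g_1$ maps the upper half of the strip into the upper half-plane. Writing $g_2/g_1=\Phi(e^{\kappa z})$ gives \eqref{pair}.

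The Nevanlinna representation of $\Phi$ gives
\[
\frac{\Phi(u)-\Phi(u')}{u-u'}=b+\int_{[0,\infty)}\frac{d\sigma(t)}{(u+t)(u'+t)},\qquad b\ge0,\ \sigma\ge0 .
\]
Substituting $r=1/(1+t)$, we obtain a finite positive measure $\varsigma$ on $[0,1]$ such that
\begin{equation}\label{rep}
e^{H}=e^{h(z_1)+h(z_2)}\,\frac{e^{\kappa z_1}-e^{\kappa z_2}}{z_1-z_2}\int\frac{d\varsigma(r)}{(1-r+re^{\kappa z_1})(1-r+re^{\kappa z_2})}.
\end{equation}
Let $\chi_r(z)=re^{\kappa z}/(1-r+re^{\kappa z})$, and let $\langle\cdot\rangle$ denote the average in $r$ against the normalized integrand in \eqref{rep}. Then
\begin{equation}\label{cov}
\partial_1\partial_2H=B_0(z_1-z_2)+\kappa^2\big(\langle\chi_r(z_1)\chi_r(z_2)\rangle-\langle\chi_r(z_1)\rangle\langle\chi_r(z_2)\rangle\big).
\end{equation}
For real $z$, $\chi_r(z)$ lies in $[0,1]$ and increases with $r$, so the covariance lies in $[0,\frac14]$. This proves \eqref{twosided}, by symmetry and continuity. \qed

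\subsection{Useful corollaries}

Let $\mathbb S=\{|\Im z|<\pi/(4\kappa)\}$, write $B_{ij}=\partial_i\partial_jH$ for $i\ne j$, and put
\[
\Sigma(y)=\max_i\sum_{j=1}^n\frac1{1+|y_i-y_j|}\ \ge1 .
\]

\begin{cor}\label{cor:bounds}
Under the assumptions of Theorem~\ref{thm:hciz}, the following hold for $y\in\R^n$, with $C$ depending only on $\kappa$.
\begin{enumerate}
\item[(a)] $H(z,y_2,\dots,y_n)$ is analytic in $z\in\mathbb S$. There, $|\partial_1H|\le C\max_k|\alpha_k|$ and $|B_{1j}|\le C$.
\item[(b)] If $y_1\le\dots\le y_n$, then $|\partial_iH-\alpha_i|\le C\Sigma(y)$.
\item[(c)] For each $j$, $\sum_{i\ne j}|B_{ij}|\le C\Sigma(y)$.
\item[(d)] For distinct $i,j,l$, $|\partial_lB_{ij}|\le C\big(|B_{ij}|+(1+|y_i-y_j|)^{-2}\big)$.
\end{enumerate}
\end{cor}

\begin{proof}
By continuity and Hurwitz's theorem, we may take the $y_i$ distinct. Note that $|B_0(x)|\le C(1+|x|)^{-2}$ on $\R$.

(a) For fixed $z$ with $|\Im z|\le\pi/(2\kappa)$, the numbers $1-r+re^{\kappa z}$ lie in one quadrant, and $|\chi_r(z)|\le1$. So for real $z_2$ the integral in \eqref{rep} has modulus at least $2^{-1/2}$ times the integral of the modulus. This gives analyticity in the wider strip, and \eqref{cov} bounds $B_{12}$. The integral in \eqref{hciz} gives $\Re H(z,\dots)-H(x,\dots)\le\max_k|\alpha_k|\,|z-x|$ for real $x$. The Borel--Carath\'eodory inequality then bounds $\partial_1H$.

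(b) Let $i<n$, and send $y_n$ to $+\infty$. By \eqref{hciz}, $\partial_iH$ tends to the same quantity for $(\alpha_1,\dots,\alpha_{n-1})$ and $(y_1,\dots,y_{n-1})$. By \eqref{twosided}, it decreases by at most $C/(1+y_n-y_i)$ on the way. Repeat this until $i$ variables remain. The derivative is then an average of $\alpha_1,\dots,\alpha_i$, so it is at most $\alpha_i$. The lower bound is symmetric.

(c) The sum $\sum_i\partial_iH$ is constant and $H$ is convex. Hence $\sum_{i\neq j}B_{ij}=-\partial_j^2H\le0$. The negative parts of the terms are bounded by \eqref{twosided}.

(d) We first show that $|\partial_1\partial_2\partial_3H|\le C$. For $s\in[-1,1]^3$, let
\[
\varphi(s)=H(y+s_1e_1+s_2e_2+s_3e_3)-\sum_{k=1}^3H(y+s_ke_k)+2H(y).
\]
By (a) and Cauchy's estimates, $\varphi$ and each $\partial_k^6\varphi$ are bounded by $C$. The interior estimate for the elliptic operator $\sum_k\partial_k^6$ and Sobolev embedding bound all third derivatives of $\varphi$ at $0$. This proves (d) when $|y_i-y_j|\le1$.

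Next, suppressing $y_3,\dots,y_n$, formula \eqref{pair} gives the identity
\[
1+(y_1-y_2)^2B_{12}=\exp\big(H(y_1,y_1)+H(y_2,y_2)-2H(y_1,y_2)\big).
\]
By \eqref{rep}, $\partial_1H$ varies by at most $2\kappa$ as $z_2$ runs over $\R$. The same holds for any pair of variables, so $\partial_3$ of the exponent above is at most $4\kappa$ in modulus. Thus $|\partial_3B_{12}|\le4\kappa(B_{12}+(y_1-y_2)^{-2})$, which covers $|y_i-y_j|\ge1$.
\end{proof}

We will also use the following linearization. Let $I$ be a compact interval, and let $H$ be any symmetric function on $I^n$ with $|\partial_i\partial_jH|\le C$ for $i\neq j$. For $y,y^*\in I^n$, put $\phi(x)=H(x,y_2,\dots,y_n)$ and $d=\sum_i|y_i^*-y_i|$. Then
\begin{equation}\label{taylor}
\Big|H(y^*)-H(y)-\sum_i\big(\phi(y_i^*)-\phi(y_i)\big)\Big|\le Cd\,(d+|I|).
\end{equation}
Indeed, on the segment $y(t)$ from $y$ to $y^*$, the lists $(y_j(t))_{j\ne i}$ and $(y_j)_{j\ne1}$ can be matched with total displacement at most $d+|I|$. So $|\partial_iH(y(t))-\phi'(y_i(t))|\le C(d+|I|)$.

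\subsection{Large $n$ asymptotics}

We return to $\alpha_k=na_k$. Let $\mu_y=\frac1n\sum\delta_{y_i}$, and let $\dd$ be the Wasserstein $1$-distance, which is the $L^1$ distance between distribution functions. Guionnet and Zeitouni \cite{GZ}, confirming a prediction of Matytsin \cite{M}, proved that $n^{-2}H_n(y)$ has a limit $\mathcal F(\mu)$ whenever the $y_i$ stay bounded and $\mu_y\to\mu$ weakly.

\begin{prop}\label{prop:rate}
For each compactly supported probability measure $\mu$ there is a function $v_\mu$, analytic in $\mathbb S$ and real on $\R$, with $v_\mu(0)=0$ and with the following properties. Let $I$ be a compact interval containing the supports of $\mu$ and $\nu$.
\begin{enumerate}
\item[(a)] In $\mathbb S$, $|v_\mu'|\le C$ and $|v_\mu'-v_\nu'|\le C\dd(\mu,\nu)$, with $C$ independent of $I$. Moreover,
\begin{equation}\label{variation}
\mathcal F(\nu)-\mathcal F(\mu)=\int v_\mu\,d(\nu-\mu)+O(\dd(\mu,\nu)^2).
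\end{equation}
\item[(b)] For $x\in I$ and $y\in I^n$, $\ |\partial_1H_n(x,y_2,\dots,y_n)-nv'_{\mu_y}(x)|\le C\log^4n$.
\item[(c)] If $\mu$ and $\nu$ have finite energy, then $\int(v_\mu-v_\nu)\,d(\mu-\nu)\le\mathcal E(\mu-\nu)$.
\end{enumerate}
\end{prop}

Part (b) relies on the following comparison, which we prove after the proposition.

\begin{lemma}\label{lem:double}
Let $\widetilde H(y)=\frac14H_{2n}(y_1,y_1,y_2,y_2,\dots,y_n,y_n)$. For $y\in I^n$ and all $i$, we have $|\partial_i\widetilde H(y)-\partial_iH_n(y)|\le C\log^4n$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:rate}]
(a) Let $\mu_y\to\mu$. By Corollary~\ref{cor:bounds}(a), the functions $n^{-1}\partial_1H_n(z,y_2,\dots,y_n)$ form a normal family in $\mathbb S$. By \eqref{taylor}, the primitive of any limit point satisfies \eqref{variation}. Taking $\nu=(1-t)\mu+t\delta_x$ with $t\to0$, we see that \eqref{variation} determines this primitive up to a constant. So the limit exists, and we call it $v_\mu'$. The two bounds follow from Corollary~\ref{cor:bounds}(a).

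(b) By Lemma~\ref{lem:double}, doubling every coordinate changes $n^{-1}\partial_1H_n(y)$ by $O(n^{-1}\log^4n)$. It does not change $y_1$ or $\mu_y$. Doubling repeatedly and summing the errors, we get the claim for $x=y_1$. Replacing $y_1$ by $x$ moves $\mu_y$ by $O(1/n)$, which gives the general case.

(c) We use Skandera's inequality \cite{Sk}; see also \cite{FP}. If a real $n\times2n$ matrix has positive maximal minors, then the product of any two complementary maximal minors is at most the product of the minors on the odd and on the even columns.

Take $n$ independent samples from $\mu$ and $n$ from $\nu$. Merge them into $t_1<\dots<t_{2n}$, and apply the inequality to $(e^{\alpha_kt_l})$. The empirical measures of the odd and of the even points both tend to $\frac12(\mu+\nu)$. For the two samples, $n^{-2}\log|\Delta|$ tends to $-\frac12\mathcal E(\mu)$ and $-\frac12\mathcal E(\nu)$, by the law of large numbers. For the odd and even points, its upper limit is at most $-\frac12\mathcal E(\frac{\mu+\nu}2)$, by semicontinuity. Hence $\mathcal F-\frac12\mathcal E$ is midpoint concave, and so it is concave on the segment from $\mu$ to $\nu$. Comparing its derivatives at the two ends, with \eqref{variation}, gives (c).
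\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:double}]
We work in the chamber $y_1<\dots<y_n$. Put
\[
b=\nabla(H_n+\log\Delta),\qquad \tilde b=\nabla(\widetilde H+\log\Delta),\qquad u=\tilde b-b .
\]
The Jacobian matrices of $b$ and $\tilde b$ are symmetric. Their rows sum to zero by translation invariance, and their off-diagonal entries are nonnegative by \eqref{twosided}. Any matrix $\mathcal M$ with these three properties satisfies, for even $q$,
\begin{equation}\label{dissip}
\sum_iw_i^{q-1}(\mathcal Mw)_i=-\sum_{i<j}\mathcal M_{ij}(w_i-w_j)(w_i^{q-1}-w_j^{q-1})\le0 .
\end{equation}
We fix an even $q\asymp\log n$, so that $\|\cdot\|_q$ and $\|\cdot\|_\infty$ are comparable on $\R^n$. Corollary~\ref{cor:bounds}(b), in dimensions $n$ and $2n$, gives
\begin{equation}\label{apriori}
|\partial_i\widetilde H-na_i|\le C\Sigma(y),\qquad \|u(y)\|_\infty\le C\Sigma(y).
\end{equation}

\emph{Step 1: an equation for $u$.} The determinant in \eqref{hciz} is an eigenfunction of the Laplacian, and $\Delta$ is harmonic. Therefore
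\begin{equation}\label{pde}
\sum_i(\partial_ib_i+b_i^2)=\sum_i\big(\partial_i^2H_n+(\partial_iH_n)^2\big)+\sum_{i\ne j}\frac{\partial_iH_n-\partial_jH_n}{y_i-y_j}=\text{const}.
\end{equation}
Consider this identity in dimension $2n$ at the doubled point, and write $i,i'$ for the two copies of the index $i$. Let $P_i=\partial_iH_{2n}$, $S_i=\partial_i^2H_{2n}$ and $T_i=\partial_i\partial_{i'}H_{2n}$. The difference quotient for the pair $(i,i')$ becomes $S_i-T_i$, so
\[
\sum_i(4S_i-2T_i+2P_i^2)+4\sum_{i\ne j}\frac{P_i-P_j}{y_i-y_j}=\text{const}.
\]
Since $\partial_i\widetilde H=P_i/2$ and $\partial_i^2\widetilde H=(S_i+T_i)/2$, this reads
\[
\sum_i(\partial_i\tilde b_i+\tilde b_i^2)=\text{const}+D,\qquad D:=\tfrac34\sum_iT_i .
\]
Subtracting \eqref{pde} and taking the gradient, we obtain, with $\mathcal M$ the Jacobian of $b$,
\begin{equation}\label{ueq}
\Big(\sum_i\partial_i^2+2\tilde b\cdot\nabla\Big)u+2\mathcal Mu=\nabla D .
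\end{equation}
For $i\ne j$, the derivative of $T_i$ in $y_j$ is $2\partial_{i'}\partial_i\partial_jH_{2n}$. We sum these terms by Corollary~\ref{cor:bounds}(c),(d). The term $i=j$ is bounded by Corollary~\ref{cor:bounds}(a) and Cauchy's estimate. Hence
\begin{equation}\label{gradD}
\|\nabla D(y)\|_\infty\le C\Sigma(y).
\end{equation}

\emph{Step 2: a maximum principle.} Let $y(t)$ solve $dy=n^{-1/2}dW+n^{-1}\tilde b(y)\,dt$, with $W$ a standard Brownian motion and $y(0)\in I^n$ in the chamber. This is Dyson's Brownian motion with an additional bounded smooth drift, so it stays in the chamber. Apply It\^o's formula to $(1+\|u\|_q^q)^{1/q}$, which is a convex function of the bounded vector $u(y(t))$. By \eqref{dissip}, \eqref{ueq} and then \eqref{apriori}, \eqref{gradD},
\begin{equation}\label{FK}
\|u(y(0))\|_\infty\le C\,\E\Sigma(y(n))+\frac Cn\int_0^n\E\Sigma(y(t))\,dt .
\end{equation}

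\emph{Step 3: the particles spread out.} Let $\bar y_i(t)=(1+t)a_i$ for $0\le t\le n$. By \eqref{bilip}, $|\bar y_i-\bar y_j|\ge(1+t)|i-j|/(\kappa n)$. So \eqref{apriori} gives
\[
|n^{-1}\tilde b_i(\bar y(t))-a_i|\le \frac{C\log n}{1+t}.
\]
Put $w=y-\bar y$ and $m(t)=(\E\|w(t)\|_q^q)^{1/q}$. We have $\tilde b(y)-\tilde b(\bar y)=\widetilde{\mathcal M}w$, where $\widetilde{\mathcal M}$ is an average of Jacobians of $\tilde b$. It\^o's formula, \eqref{dissip} and H\"older's inequality give
\[
m'(t)\le\frac{C\log n}{1+t}+\frac{Cq}{n\,m(t)},\qquad m(0)\le C .
\]
Thus $m(t)\le C\log^2n$ for $t\le n$. Any unit interval contains at most $Cn(1+\|w\|_\infty)/(1+t)$ of the $y_i(t)$, and $\Sigma$ is at most $C\log n$ times this number. So $\E\Sigma(y(t))\le Cn\log^3n/(1+t)$, and \eqref{FK} completes the proof.
\end{proof}

\section{Equilibrium measure and rigidity}\label{sec:eq}

From now on we treat the two models together. On any compact interval $I$, both have the following properties, for some complex neighborhood $\Omega$ of $I$.
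\begin{enumerate}
\item[(H1)] For $y\in I^n$, $\partial_1H_n(z,y_2,\dots,y_n)$ is analytic and $O(n)$ in $\Omega$, and its derivatives in $y_2,\dots,y_n$ are $O(1)$.
\item[(H2)] In $\Omega$, $v_\mu'$ is analytic and $O(1)$, and $|v_\mu'-v_\nu'|\le C\dd(\mu,\nu)$.
\item[(H3)] Parts (b) and (c) of Proposition~\ref{prop:rate} hold.
\end{enumerate}
For \eqref{source} this was shown in Section~\ref{sec:hciz}. For \eqref{bio}, the left side of (c) equals $\mathcal E(\mu-\nu)-\mathcal E(f_*(\mu-\nu))$, and the energy of a measure of mass zero is nonnegative. The other properties follow from the analyticity of $\log\frac{f(x)-f(y)}{x-y}$.

We write $L^\sigma(z)=\int\log|z-y|\,d\sigma(y)$. The equilibrium measure $\mu$ of a continuous field $U$ on $I$ is characterized by the fact that $2L^\mu-U$ attains its maximum over $I$ at every point of $\supp\mu$ \cite{ST}.

\subsection{Equilibrium measure}

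\begin{lemma}\label{lem:stable}
Let $\mu$ and $\nu$ be the equilibrium measures on $I$ of $V-v_\mu$ and $V-v_\nu+e$, respectively. Then $\dd(\mu,\nu)\le C\sup_I|e'|$, where $C$ depends only on $I$.
\end{lemma}

\begin{proof}
Let $\tau=\nu-\mu$. Integrate both variational conditions against $\tau$ and subtract. With (H3) this gives
\[
2\mathcal E(\tau)\le\int(v_\nu-v_\mu-e)\,d\tau\le\mathcal E(\tau)+\sup_I|e'|\;\dd(\mu,\nu).
\]
A $1$-Lipschitz function on $I$ extends to a function of bounded $\dot H^{1/2}$ seminorm, so $\dd(\mu,\nu)^2\le C\mathcal E(\tau)$. The claim follows.
\end{proof}

By Schauder's theorem there is a $\mu$ which is the equilibrium measure on $I$ of $V-v_\mu$. It is unique by Lemma~\ref{lem:stable}. To pass to the real line, take $I\supset[0,1]$. In both models the function $\Lambda=2L^\mu+v_\mu$ satisfies
\begin{equation}\label{confine}
\Lambda(x)-\int_0^1\Lambda(s)\,ds\le C\omega(x)\qquad\text{whenever }\omega(x)\ge\max_{\supp\mu}\omega,
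\end{equation}
with $C$ independent of $I$ and $\mu$. Apply this at the point of $\supp\mu$ where $\omega$ is largest, and use \eqref{growth}. We find that $\supp\mu$ lies in a compact set independent of $I$. For large $I$, \eqref{confine} also gives the variational inequality outside $I$. This proves the first statement of Theorem~\ref{thm:compare}(a).

The bound \eqref{confine} also holds for
\[
\Lambda(x)=\frac1n\Big(2\sum_{j\ge2}\log|x-y_j|+H_n(x,y_2,\dots,y_n)\Big),\qquad \omega(x)\ge\max_{j\geq 2}\omega(y_j).
\]
By Jensen's inequality, the conditional density of $y_1$ at such an $x$ is at most $e^{-n(V(x)-C\omega(x))}$. So for large $I$, the probability that some particle lies outside $I$ is exponentially small. The same holds for the unitary ensemble with field $U$.

All of this is uniform for the fields $V_n$ of Theorem~\ref{thm:compare}(c). We fix such an $I$, with all the supports in its interior, and condition all ensembles to lie in $I$. By Lemma~\ref{lem:stable} and (H2), after shrinking $\Omega$,
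\begin{equation}\label{close}
\dd(\mu_n,\mu)+\sup_\Omega|U_n'-U'|\le Cn^{-c'} .
\end{equation}

\subsection{Rigidity}

\begin{lemma}\label{lem:fekete}
Fix a compact interval $I$ and $C_0>0$. Let $(y_1,\dots,y_m)\in I^m$ be random, with $m$ large. Suppose that the conditional density of each $y_i$, given the others, is proportional to $e^{-Q_i(x)}\prod_{j\ne i}(x-y_j)^2$. Here $Q_i$ may depend on the other particles, and $|Q_i(x)-Q_i(x')|\le m^{C_0}|x-x'|^{1/2}$.

Then each $y_i$ has density at most $m^C$, and with probability at least $1-m^{-3}$ the following holds. Let $\log m\le K\le m/2$, let $Q$ be a function on $I$, and let $\sigma$ be a positive measure on $I$, such that
\[
\max_i\osc_I(Q_i-Q)\le K,\qquad|\sigma(I)-m|\le K,\qquad\sup_I|L^\sigma|\le C_0m\log m,
\]
and such that $2L^\sigma-Q$ attains its maximum at every point of $\supp\sigma$. Then
\[
\sup_x\big|\#\{i:y_i\le x\}-\sigma((-\infty,x])\big|\le CK\log^2m .
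\]
\end{lemma}

\begin{proof}
Let $F_i(x)=2\sum_{j\ne i}\log|x-y_j|-Q_i(x)$. On an interval of length $m^{-2C_0}$ containing a maximum point of $F_i$, the function $Q_i$ varies by at most $1$. Markov's inequality for $\prod_{j\neq i}(x-y_j)$ on this interval shows that $F_i\ge\max F_i-C$ on a subinterval of length $m^{-C}$. So the conditional density of $y_i$ is at most $m^Ce^{F_i-\max F_i}$.

Let $\epsilon$ be a sufficiently large negative power of $m$. By the density bound, with probability at least $1-m^{-3}$ the particles are $\epsilon$-separated from each other and from $\partial I$, and
\begin{equation}\label{fekete}
F_i(y_i)\ge\max_IF_i-C\log m\qquad\text{for all } i .
\end{equation}
The rest of the proof is deterministic. Add constants to the $Q_i$ so that $|Q_i-Q|\le K$. Let $\tilde\xi$ be obtained by spreading each $\delta_{y_i}$ uniformly over an interval of length $\epsilon^2$ centered at $y_i$, and put $F=2L^{\tilde\xi}-Q$.

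On the $i$-th small interval, $F=F_i(y_i)+O(K)$. For any $x\in I$, choose $x^*\in I$ within $2\epsilon^2$ of $x$ and at distance at least $\epsilon^2$ from all particles. Then $F(x)=F_i(x^*)+O(K)$ for every $i$. So \eqref{fekete} gives $F\ge\sup_IF-CK$ on $\supp\tilde\xi$.

Put $K'=K\log m$, and rescale $\sigma$ to have mass $m$. This changes $L^\sigma$ on $I$, and the distribution function of $\sigma$, by $O(K')$. Thus for some constant $\ell$,
\[
L^{\tilde\xi}-L^\sigma\le\ell+CK'\ \text{ on }\supp\sigma,\qquad
L^{\tilde\xi}-L^\sigma\ge\ell-CK'\ \text{ on }\supp\tilde\xi .
\]
The principle of domination \cite[Theorem II.3.2]{ST} states that, for compactly supported measures of equal mass and finite energy, an inequality $L^{\sigma_1}\le L^{\sigma_2}+\text{const}$ on $\supp\sigma_2$ extends to $\C$. So both inequalities hold on $\C$. The difference vanishes at infinity, and hence $|L^{\tilde\xi}-L^\sigma|\le CK'$ everywhere.

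It follows that $|\int\chi\,d(\tilde\xi-\sigma)|\le CK'\|\partial\bar\partial\chi\|_{L^1}$ for $\chi\in C_c^2(\C)$. On $I$, a smooth step of width $\epsilon$ is a sum of $O(\log m)$ dyadic bumps, each of which has an extension with $\|\partial\bar\partial\chi\|_{L^1}\le C$. We bound $1_{(-\infty,x]}$ above and below by such steps. Since intervals of length $2\epsilon$ have bounded $\tilde\xi$-mass, the claim follows.
\end{proof}

\begin{proof}[Proof of \eqref{rigid}]
We apply Lemma~\ref{lem:fekete} twice on the same event. By (H3), up to additive constants, $Q_i=n(V-v_{\mu_y})+O(\log^4n)$. Let $\nu$ be the equilibrium measure on $I$ of $V-v_{\mu_y}$. The lemma with $\sigma=n\nu$ gives $\dd(\mu_y,\nu)\le Cn^{-1}\log^6n$.

Lemma~\ref{lem:stable} with $e=v_\nu-v_{\mu_y}$ now gives the same bound for $\dd(\nu,\mu)$. Therefore $Q_i=nU+O(\log^6n)$, and the lemma with $\sigma=n\mu$ gives \eqref{rigid}.
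\end{proof}

The same proof gives \eqref{rigid}, with $\mu_n$ in place of $\mu$, for the model with field $V_n$. For the unitary ensemble with field $U_n$, it follows directly from Lemma~\ref{lem:fekete}.

\section{Local statistics}\label{sec:local}

\subsection{Preliminaries}

We take $x_0=0\in\supp\mu$, with exponent $\gamma$, and put $p=1+\gamma$. Let $G(z)=\int\frac{d\mu(y)}{z-y}$, and let $\zeta=U-2L^\mu+\text{const}\ge0$ vanish on $\supp\mu$. By \cite{DKM}, the function
\[
\mathcal R(z)=(U'(z)-2G(z))^2=U'(z)^2-4\int\frac{U'(z)-U'(y)}{z-y}\,d\mu(y)
\]
is analytic near $I$, and $\psi=\frac1{2\pi}\sqrt{\max(-\mathcal R,0)}$. Off the support, $|\zeta'|=\sqrt{\mathcal R}$. We have $\mathcal R(z)=z^{2\gamma}r(z)$ with $r(0)\ne0$, and $r(0)<0$ if $\gamma$ is an integer. The same formula shows that the densities of the $\mu_n$ are uniformly bounded.

For small $R>0$, define on $[-1,1]$
\[
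\psi_R(x)=R^{-\gamma}\psi(Rx),\qquad Q_R(x)=R^{-p}\zeta(Rx)+2\int_{-1}^1\log|x-y|\,\psi_R(y)\,dy,
\]
and let $G_R(z)=\int_{-1}^1\frac{\psi_R(y)}{z-y}dy$. With $N=nR^p$, we have
\begin{equation}\label{QR}
NQ_R(x/R)=nU(x)-2n\int_{|y|>R}\log|x-y|\,d\mu(y)+\text{const}.
\end{equation}
Thus $Q_R$ is analytic in the unit disk, and
\begin{equation}\label{sR}
s_R:=Q_R'-2G_R\qquad\text{satisfies}\qquad s_R(z)^2=z^{2\gamma}r(Rz).
\end{equation}
The $\psi_R$ are uniformly H\"older continuous. So \eqref{sR} shows that $Q_R'$ has at most logarithmic singularities at $\pm1$, and that $(1-z^2)Q_R'(z)$ is bounded in the disk, uniformly in $R$. Finally, uniformly on $[-1,1]$,
\begin{equation}\label{Q0}
\psi_R=\psi_0+O(R),\qquad Q_R=Q_0+O(R),
\end{equation}
where $\psi_0$ and $Q_0$ depend only on $\gamma$ and $r(0)$.

Fix $c_0,C_0>0$. For a real function $g$ on $[-1,1]$, let $\|g\|$ be the infimum of
\[
\int\frac{|\varpi|(dz)}{\dist(z,[-1,1])}\qquad\text{over all representations}\qquad g(x)=\text{const}+\Re\int\frac{\varpi(dz)}{z-x},
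\]
where $\varpi$ is a complex measure on $\{|z|=2\}\cup\{z\in\R:|z|\ge1+N^{-C_0}\}$. Then
\begin{equation}\label{gbounds}
\osc g\le2\|g\|,\qquad (1-x^2)|g'(x)|\le2\|g\|,\qquad|g'(x)|\le N^{C_0}\|g\| .
\end{equation}
If $g$ is analytic in $|z|\le2$, Cauchy's formula gives $\|g\|\le C\sup_{|z|\le2}|g'|$.

Let $\mathbb O(m,g)$ be the law on $[-1,1]^m$ with density proportional to $\Delta(x)^2\prod_ie^{-NQ_R(x_i)+g(x_i)}$. It is determinantal. Its kernel is the projection on the span of $\varphi_0,\dots,\varphi_{m-1}$, the orthonormal polynomials multiplied by the square root of the weight. We call $(m,g)$ \emph{admissible} if
\[
\Big|m-N\int_{-1}^1\psi_R\Big|\le N^{1-c_0},\qquad\|g\|\le N^{1-c_0}.
\]

The theorems follow from three lemmas, which are proved in Section~\ref{sec:lemmas}. In the first two, $N$ is large, and the constants do not depend on $N$ or $R$.

\begin{lemma}\label{lem:nevai}
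There is $c_1\in(0,\frac1{2p})$ such that, for admissible $(m,g)$ and $N^{-c_1}\le\eta\le\frac18$,
\[
\int_{-\eta}^\eta(\varphi_{m-1}^2+\varphi_m^2)\,dx\le C\sqrt\eta .
\]
\end{lemma}

\begin{lemma}\label{lem:tv}
For admissible $(m,g)$ and $(\tilde m,\tilde g)$, and $\eta$ as above, the restrictions of $\mathbb O(m,g)$ and $\mathbb O(\tilde m,\tilde g)$ to $[-\eta,\eta]$ are within total variation distance
\[
C\sqrt\eta\,\big(|m-\tilde m|+\|g-\tilde g\|\big).
\]
\end{lemma}

\begin{lemma}\label{lem:condition}
Let $R\asymp n^{-\rho}$ with $0<\rho<1/p$, and let $N=nR^p$. If the fields $V_n$ are not all equal to $V$, assume that $\rho$ is sufficiently small. There are $c_0,C_0$ and a deterministic pair $(m_n,g_n)$ such that the following holds, both for the model with field $V_n$ and for the unitary ensemble with field $U_n$. The law of the points $y_i/R$ in $[-1,1]$ is within total variation distance $n^{-c}$ of a mixture of admissible laws $\mathbb O(m,g)$ with
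\[
|m-m_n|+\|g-g_n\|\le(\log n)^C .
\]
If $V_n=V$, then $m_n=N\int_{-1}^1\psi_R$ and $g_n=0$.
\end{lemma}

\subsection{Proof of Theorems \ref{thm:compare} and \ref{thm:univ}}

For Theorem~\ref{thm:compare}(b) and (c), take $R=n^{-\rho}$ with $\rho\le\delta/2$ small, and $\eta=\max(n^{-\delta/2},N^{-c_1})$. Then $[-n^{-\delta},n^{-\delta}]\subset[-\eta R,\eta R]$. By Lemmas~\ref{lem:tv} and~\ref{lem:condition}, the total variation distance is at most $\sqrt\eta\,(\log n)^C+2n^{-c}$, as required.

By part (b), it suffices to prove Theorem~\ref{thm:univ} for unitary ensembles. After an affine change of variables, we may assume that $c_*=1$ and that $\supp\mu$ contains a right neighborhood of $0$. Then $r(0)=-4\pi^2$, so $\psi_0$ and $Q_0$ depend only on $\gamma$.

Consider two such fields with the same $\gamma$, in dimensions $n$ and $\tilde n\in[n,2n]$. Choose
\[
N=n^{1/(4p)},\qquad R=(N/n)^{1/p},\qquad\tilde R=(N/\tilde n)^{1/p},
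\]
and apply Lemma~\ref{lem:condition} to each ensemble, with common values of $c_0$ and $C_0$. By \eqref{Q0}, the two reference potentials differ by $O(R)$. Replacing one by the other changes each density $\mathbb O(m,g)$ by a factor $e^{O(N^2R)}=1+O(n^{-1/(4p)})$. The two reference masses differ by $O(NR)=o(1)$. So by Lemma~\ref{lem:tv}, the two rescaled processes on $[-N^{-c_1},N^{-c_1}]$ are within distance $n^{-c}$ for large $n$.

In both ensembles the microscopic variable is $N^{1/p}x$, and $N^{1/p-c_1}\to\infty$. First take the two fields equal, and sum the errors over dyadic values of $n$. We see that on each bounded interval the microscopic laws converge in total variation, at rate $O(n^{-c})$. The limits are consistent and define a point process. Taking two different fields shows that this process depends only on $\gamma$. \qed

\subsection{Proof of Lemmas \ref{lem:nevai}--\ref{lem:condition}}\label{sec:lemmas}

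We use the stochastic domination theorem of \cite{Go,Ly}: determinantal processes with finite rank Hermitian kernels $0\le\mathcal K\le\mathcal K'\le1$ can be coupled so that the first is contained in the second.

\begin{proof}[Proof of Lemma \ref{lem:nevai}]
We treat $\varphi_m$, the proof for $\varphi_{m-1}$ being the same. Let $|z|\le\frac12$, $\Im z>0$, and $S(z)=\sum_i(z-x_i)^{-1}$. Apply Lemma~\ref{lem:fekete} with $Q=NQ_R$ and $d\sigma=N\psi_R\,dx$, using \eqref{gbounds}. This gives, under $\mathbb O(m,g)$,
\begin{equation}\label{locallaw}
\E|S(z)-NG_R(z)|\le CN^{1-c}/\Im z .
\end{equation}
The function $\chi(x)=\frac{1-x^2}{z-x}=\frac{1-z^2}{z-x}+z+x$ vanishes at $\pm1$. Integration by parts along it yields the loop equation
\[
\E\big[(1-z^2)S(z)^2\big]+m^2=\E\sum_i\chi(x_i)\,(NQ_R'-g')(x_i).
\]

Couple $\mathbb O(m,g)$ and $\mathbb O(m+1,g)$ so that the second consists of the first and one more particle $X$. The density of $X$ is $\varphi_m^2$. The difference of the two loop equations is
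\[
(1-z^2)\,\E\Big[\frac{2S(z)}{z-X}+\frac1{(z-X)^2}\Big]+2m+1=\E\big[\chi(X)(NQ_R'-g')(X)\big].
\]
Put $\Gamma(z)=\E(z-X)^{-1}$ and $q(z)=(1-z^2)Q_R'(z)$. Divide by $N$, and use \eqref{locallaw} and \eqref{gbounds}. We get
\begin{equation}\label{linear}
s_R(z)\Gamma(z)=h(z)+O\Big(\frac{N^{-c}}{(\Im z)^2}\Big),\qquad
h(z)=\frac1{1-z^2}\Big(\frac{2m+1}N+\E\frac{q(z)-q(X)}{z-X}\Big).
\end{equation}
The function $h$ is analytic and bounded in $|z|\le\frac12$, and real on the real axis. By \eqref{sR}, in the upper half-disk,
\[
\frac{h(z)}{s_R(z)}=\sum_{k\ge0}b_kz^{k-\gamma},\qquad|b_k|\le C2^k .
\]
If $\gamma$ is an integer, the $b_k$ are purely imaginary, because $r(0)<0$.

Choose $c_1$ so small that \eqref{linear} gives $|\Gamma-h/s_R|\le C$ for $\Im z\ge\frac12N^{-2c_1}$. Since $|\Gamma(z)|\le1/\Im z$, we have $|h/s_R|\le C\eta^{-2}$ on the arc $|z|=\eta^2$, $\frac\pi4\le\arg z\le\frac{3\pi}4$. The terms with $k\ge\gamma-1$ sum to $O(\eta^{-2})$ there. The finitely many other powers of $z$ are linearly independent on the arc, so by scaling
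\[
|b_k|\le C\eta^{2(\gamma-1-k)}\qquad\text{for } k<\gamma-1 .
\]

Now consider $\eta\Im(h/s_R)$ at $z=i\eta$, and recall that $2\gamma$ is an integer. A term with $k<\gamma-1$ contributes $O(\eta^{\gamma-1-k})=O(\sqrt\eta)$. The terms with $k>\gamma-1$ contribute $O(\sqrt\eta)$ in total. If there is a term with $k=\gamma-1$, then $b_k/(i\eta)$ is real and contributes nothing. Therefore
\[
\mathbb P(|X|\le\eta)\le2\eta\,|\Im\Gamma(i\eta)|\le C\sqrt\eta . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tv}]
The total variation distance between determinantal processes with finite rank Hermitian kernels is at most the trace norm $\|\mathcal K'-\mathcal K\|_1$. For ordered kernels this follows from the coupling above. In general, by continuity we may assume that both kernels have their spectrum in $(0,1)$ on a common finite-dimensional space. We then pass from one to the other by small steps, alternating along the positive and negative parts of $\mathcal K'-\mathcal K$.

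Let $J=[-\eta,\eta]$. By Lemma~\ref{lem:nevai}, changing $m$ by one changes the kernel on $J$ by at most $C\sqrt\eta$ in trace norm. Next fix $m$, and let $\Pi$ be the kernel for $g+t\dot g$, where $\dot g=\tilde g-g$ and $0\le t\le1$. All these pairs are admissible, and
\[
\partial_t\Pi=\tfrac12\big((1-\Pi)\dot g\Pi+\Pi\dot g(1-\Pi)\big).
\]
By the definition of $\|\dot g\|$, it suffices to prove for $u(x)=(z-x)^{-1}$ and $|z|>1$ that
\begin{equation}\label{rank}
\|1_J(1-\Pi)u\Pi1_J\|_1\le C\sqrt\eta\,/\dist(z,[-1,1]).
\end{equation}

By the Christoffel--Darboux formula, the range of $[x,\Pi]$ is $\mathcal S=\operatorname{span}(\varphi_{m-1},\varphi_m)$. Moreover,
\[
[u,\Pi]=u[x,\Pi]u,\qquad(1-\Pi)u\Pi=[u,\Pi]\Pi=(1-\Pi)[u,\Pi].
\]
So $(1-\Pi)u\Pi$ has rank at most two. Its left and right singular vectors lie in $u\mathcal S$ and $\bar u\mathcal S$, and its norm is at most $1/\dist(z,[-1,1])$. Since $\max_J|u|\le4\min_{[-1,1]}|u|$, Lemma~\ref{lem:nevai} shows that every unit vector $e$ in these two spaces satisfies $\|1_Je\|_{L^2}\le C\eta^{1/4}$. This proves \eqref{rank}.
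\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:condition}]
The unitary case is obtained below by putting $H_n=0$, $v=0$ and $V_n=U_n$. We write $K$ for a power of $\log n$ which may increase finitely many times. Let $\xi=\sum\delta_{y_i}$ and $R'=R+n^{-C_1}$, with $C_1$ large.

By Section~\ref{sec:eq}, with probability at least $1-2n^{-2}$ the bound \eqref{rigid} holds for $\mu_n$, and no particle lies in $R\le|x|\le R'$. Condition on the particles outside $[-R,R]$. Discarding a set of probability $O(1/n)$, we may assume that this event has conditional probability at least $1-1/n$. Fix one configuration $y^0$ in the event with the given outside particles. The number $m$ of inside particles satisfies $|m-m_n|\le K$, where $m_n=n\mu_n([-R,R])$.

Let $\phi(x)=H_n(x,y_2^0,\dots,y_n^0)$. We compare the conditional law with the orthogonal polynomial ensemble of $m$ particles on $[-R,R]$ with weight
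\begin{equation}\label{weight}
e^{\phi(x)-nV_n(x)}\prod_{|y_j|>R}(x-y_j)^2 .
\end{equation}
By \eqref{QR}, up to a constant and an error $O(n^{-3})$, the logarithm of this weight is $(-NQ_R+g_n+\hat g)(x/R)$, where
\begin{align*}
g_n(x/R)&=n(U-U_n)(x)+2n\int_{|y|>R'}\log|x-y|\,d(\mu_n-\mu)(y),\\
\hat g(x/R)&=\phi(x)-nv_{\mu_n}(x)+2\int_{|y|>R'}\log|x-y|\,d(\xi-n\mu_n)(y).
\end{align*}

We first estimate $\|\hat g\|$, choosing $C_0$ so that $R'/R\ge1+N^{-C_0}$. By (H1)--(H3) and rigidity, $\phi'-nv_{\mu_n}'$ is $O(K)$ on $I$ and $O(n)$ in $\Omega$. By the two-constants theorem it is $O(Kn^{CR})=O(K)$ in $|z|\le2R$, so this part of $\hat g$ has norm $O(K)$. For a compactly supported signed measure $\tau$, put $D(y)=\tau((y,\infty))$. Then
\begin{gather*}
\int_{y>R'}\log(y-x)\,d\tau(y)=D(R')\log(R'-x)+\int_{R'}^\infty\frac{D(y)\,dy}{y-x},\\
\log(R'-x)=\log(3R-x)-\int_{R'}^{3R}\frac{dy}{y-x}.
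\end{gather*}
So if $\tau$ is supported in $I$, this function of $x/R$ has norm at most $C\log n\,\sup|D|$. The same holds for $y<-R'$. Hence $\|\hat g\|\le K$.

By \eqref{close} and the boundedness of $\psi$, the distribution functions of $\mu_n$ and $\mu$ differ by $O(n^{-c'/2})$. The same estimates therefore give
\[
\Big|m_n-N\int_{-1}^1\psi_R\Big|+\|g_n\|\le Cn^{1-c'/2}\log n,
\]
and the left side is zero if $V_n=V$. Under our assumption on $\rho$, the pair $(m,g_n+\hat g)$ is thus admissible for some $c_0>0$.

It remains to compare the two laws. Apply Lemma~\ref{lem:fekete} to \eqref{weight}, rescaled to $[-1,1]$, with $\sigma$ the image of $n\mu_n|_{[-R,R]}$, and with $Q$ given by \eqref{QR} for $U_n$ and $\mu_n$. Then $\osc(Q_i-Q)\le K$. So under both laws, with probability $1-O(n^{-c})$, the counting function of the inside particles is within $K$ of that of $y^0$.

On this event, with the particles labeled in increasing order, $\sum_i|y_i-y_i^0|\le2RK$. By \eqref{taylor},
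\[
H_n(y)=\text{const}+\sum_{|y_i|\le R}\phi(y_i)+O(RK).
\]
So on this event the ratio of the two densities is a constant times $1+O(RK)$. The total variation distance is therefore $O(RK+n^{-c})$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Bl} H.-P. Blatt. On the distribution of simple zeros of polynomials. \emph{J. Approx. Theory} 69, 1992.

\bibitem{BDK} P. Bleher, S. Delvaux, and A. B. J. Kuijlaars. Random matrix model with external source and a constrained vector equilibrium problem. \emph{Comm. Pure Appl. Math.} 64, 2011.

\bibitem{BI} P. Bleher and A. Its. Double scaling limit in the random matrix model: the Riemann--Hilbert approach. \emph{Comm. Pure Appl. Math.} 56, 2003.

\bibitem{BK} P. Bleher and A. B. J. Kuijlaars. Large $n$ limit of Gaussian random matrices with external source. III. Double scaling limit. \emph{Comm. Math. Phys.} 270, 2007.

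\bibitem{Bor} A. Borodin. Biorthogonal ensembles. \emph{Nuclear Phys. B} 536, 1999.

\bibitem{BEY} P. Bourgade, L. Erd\H os, and H.-T. Yau. Universality of general $\beta$-ensembles. \emph{Duke Math. J.} 163, 2014.

\bibitem{BoH} P. Bourgade and J. Huang. Loop equations characterize random matrix statistics. arXiv:2607.07617.

\bibitem{BH} E. Br\'ezin and S. Hikami. Level spacing of random matrices in an external source. \emph{Phys. Rev. E} 58, 1998.

\bibitem{CIK} T. Claeys, A. Its, and I. Krasovsky. Higher-order analogues of the Tracy--Widom distribution and the Painlev\'e II hierarchy. \emph{Comm. Pure Appl. Math.} 63, 2010.

\bibitem{CK} T. Claeys and A. B. J. Kuijlaars. Universality of the double scaling limit in random matrix models. \emph{Comm. Pure Appl. Math.} 59, 2006.

\bibitem{CKLW} T. Claeys, A. B. J. Kuijlaars, K. Liechty, and D. Wang. Propagation of singular behavior for Gaussian perturbations of random matrices. \emph{Comm. Math. Phys.} 362, 2018.

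\bibitem{CV} T. Claeys and M. Vanlessen. Universality of a double scaling limit near singular edge points in random matrix models. \emph{Comm. Math. Phys.} 273, 2007.

\bibitem{CW1} T. Claeys and D. Wang. Random matrices with equispaced external source. \emph{Comm. Math. Phys.} 328, 2014.

\bibitem{CW2} T. Claeys and D. Wang. Universality for random matrices with equi-spaced external source: a case study of a biorthogonal ensemble. arXiv:2202.03827.

\bibitem{DKM} P. Deift, T. Kriecherbauer, and K. T.-R. McLaughlin. New results on the equilibrium measure for logarithmic potentials in the presence of an external field. \emph{J. Approx. Theory} 95, 1998.

\bibitem{DKMVZ} P. Deift, T. Kriecherbauer, K. T.-R. McLaughlin, S. Venakides, and X. Zhou. Uniform asymptotics for polynomials orthogonal with respect to varying exponential weights and applications to universality questions in random matrix theory. \emph{Comm. Pure Appl. Math.} 52, 1999.

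\bibitem{ERSY} L. Erd\H os, J. A. Ram\'irez, B. Schlein, and H.-T. Yau. Universality of sine-kernel for Wigner matrices with a small Gaussian perturbation. \emph{Electron. J. Probab.} 15, 2010.

\bibitem{FP} M. Farber and A. Postnikov. Arrangements of equal minors in the positive Grassmannian. \emph{Adv. Math.} 300, 2016.

\bibitem{FG} A. Figalli and A. Guionnet. Universality in several-matrix models via approximate transport maps. \emph{Acta Math.} 217, 2016.

\bibitem{Go} A. Goldman. The Palm measure and the Voronoi tessellation for the Ginibre process. \emph{Ann. Appl. Probab.} 20, 2010.

\bibitem{GV} F. G\"otze and M. Venker. Local universality of repulsive particle systems and random matrices. \emph{Ann. Probab.} 42, 2014.

\bibitem{GZ} A. Guionnet and O. Zeitouni. Large deviations asymptotics for spherical integrals. \emph{J. Funct. Anal.} 188, 2002. Addendum, 216, 2004.

\bibitem{HC} Harish-Chandra. Differential operators on a semisimple Lie algebra. \emph{Amer. J. Math.} 79, 1957.

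\bibitem{HS} B. Helffer and J. Sj\"ostrand. On the correlation for Kac-like models in the convex case. \emph{J. Stat. Phys.} 74, 1994.

\bibitem{IZ} C. Itzykson and J.-B. Zuber. The planar approximation. II. \emph{J. Math. Phys.} 21, 1980.

\bibitem{KV} T. Kriecherbauer and M. Venker. Edge statistics for a class of repulsive particle systems. \emph{Probab. Theory Related Fields} 170, 2018.

\bibitem{KM} A. B. J. Kuijlaars and E. Mi\~na-D\'iaz. Universality for conditional measures of the sine point process. \emph{J. Approx. Theory} 243, 2019.

\bibitem{Ly} R. Lyons. Determinantal probability: basic properties and conjectures. In \emph{Proceedings of the International Congress of Mathematicians, Seoul 2014}, Vol.~IV.

\bibitem{MFS} A. Mart\'inez-Finkelshtein and G. L. F. Silva. Spectral curves, variational problems and the Hermitian matrix model with external source. \emph{Comm. Math. Phys.} 383, 2021.

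\bibitem{M} A. Matytsin. On the large-$N$ limit of the Itzykson--Zuber integral. \emph{Nuclear Phys. B} 411, 1994.

\bibitem{ST} E. B. Saff and V. Totik. \emph{Logarithmic Potentials with External Fields}. Springer, 1997.

\bibitem{Sk} M. Skandera. Inequalities in products of minors of totally nonnegative matrices. \emph{J. Algebraic Combin.} 20, 2004.

\bibitem{W} D. Wang. Hard edge universality of Muttalib--Borodin ensembles with real parameter $\theta$. arXiv:2312.14840.

\bibitem{WX} D. Wang and S.-X. Xu. Hard to soft edge transition for the Muttalib--Borodin ensembles with integer parameter $\theta$. arXiv:2501.16746.

\bibitem{ZJ} P. Zinn-Justin. Universality of correlation functions of Hermitian random matrices in an external field. \emph{Comm. Math. Phys.} 194, 1998.

\end{thebibliography}
\end{document}
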